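\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\renewcommand{\setminus}{{\smallsetminus}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Mod}{\mathrm{Mod}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Cosets of gluing maps and ranks of knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed orientable $3$-manifold, and in particular $S^3$, contains hyperbolic knots for which the rank of the knot group is smaller than the Heegaard genus of the exterior. This answers a question of Tao Li. The difference can be arbitrarily large, and can be made at least a fixed fraction of the genus. The knots come in families indexed by cosets of free subgroups of mapping class groups. As an application we obtain hyperbolic integral homology spheres whose genus exceeds their rank by an arbitrarily large amount.
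\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A Heegaard splitting of genus $g$ of a closed $3$-manifold, or of a knot exterior, gives a presentation of the fundamental group with $g$ generators. Waldhausen \cite{Wal78} asked whether a splitting of minimal genus always gives a generating set of minimal size. For closed manifolds the answer is negative, by work of Boileau and Zieschang \cite{BZ} in the Seifert fibered case and of Li \cite{Li13} in the hyperbolic case. This article is about the case of knots.

For a compact orientable $3$-manifold $M$, let $g(M)$ be its Heegaard genus and let $r(M)$ be the \textit{rank} of $\pi_1(M)$, that is, its least number of generators. We write $E(K)$ for the exterior of a knot $K$. The tunnel number of $K$ is $t(K)=g(E(K))-1$, so the group of $K$ is generated by $t(K)+1$ elements. The following question is raised at the end of \cite{Li13}.

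\begin{question}\label{question}
Is there a knot $K\subset S^3$ with $r(E(K))<g(E(K))$? Is there a prime one?
\end{question}

Our main result gives hyperbolic, hence prime, examples. It applies to any ambient manifold.

\begin{theorem}\label{thm:main}
There is an integer $\rho>0$ with the following property. Let $Y$ be a closed, connected, orientable $3$-manifold. For every sufficiently large integer $m$ there is a hyperbolic knot $K\subset Y$ such that
$$r(E(K))\leqslant r(Y)+\rho m+1 \quad \text{and} \quad g(E(K))\geqslant g(Y)+(\rho+1)m+1.$$
\end{theorem}

Since $g(Y)\geqslant r(Y)$, the genus of these knot exteriors exceeds their rank by at least $m$. The ratio of rank to genus stays bounded away from $1$ as $m\to\infty$. For $Y=S^3$ we obtain the following.

\begin{corollary}\label{cor:tunnel}
For every $n$ there are infinitely many hyperbolic knots $K\subset S^3$ whose group is generated by fewer than $t(K)-n$ elements.
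\end{corollary}

Our use of twists and cosets follows the work of Detcherry and Kalfagianni \cite{DK} on the conjecture of Andersen, Masbaum and Ueno. They start with a closed manifold on which an invariant, the growth rate of the Turaev--Viro invariants, is known to be large. The invariant does not increase under filling, so the lower bound passes to link complements. They then use Stallings twists, which preserve the ambient manifold, and distance in the curve graph to produce whole cosets of hyperbolic examples.

Heegaard genus does not increase under filling either, and our starting manifold is that of Boileau and Zieschang. The difficulty is that drilling also increases the rank, by an amount over which we have no control. The new step is Proposition \ref{prop:attach}, which makes such control unnecessary. All the additional generators can be taken to be meridians. For each of them we attach, along an annulus, a piece whose fundamental group contains that meridian. When the drilling is undone, each piece survives as a connected summand. By Haken's lemma it then contributes to the genus at least as much as it cost in rank.

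Two further ideas are taken from \cite{Li13}. Li also attaches pieces along annuli so that conjugates of their groups supply generators, and he closes up his examples by a gluing map of large distance. For the latter step we use his amalgamation theorem \cite{Li10}. We do not use the examples or the genus estimates of \cite{Li13}. The other ingredients are the excellent arcs of Myers \cite{Myers} and the high distance knots of Minsky, Moriah and Schleimer \cite{MMS}.

\subsection{Earlier work and an application to closed manifolds}
The manifolds of \cite{BZ} have rank two and genus three. Schultens and Weidmann \cite{SW} found graph manifolds for which $g-r$ is arbitrarily large. Ab\'ert and Nikolov \cite{AN} related the hyperbolic case to the fixed price problem, and Li \cite{Li13} constructed closed hyperbolic manifolds with $g-r$ arbitrarily large. In the other direction, Souto \cite{Souto} proved that $r=g$ for mapping tori of high powers of a pseudo-Anosov map.

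For knots in $S^3$ the known results point to equality. Norwood \cite{Norwood} showed that two-generator knots are prime. More generally, a connected sum of $n$ non-trivial knots has genus at least $n+1$ by Scharlemann and Schultens \cite{SS}, and rank at least $n+1$ by Weidmann \cite{Weidmann}. Lustig and Moriah \cite{LM} proved that $r=g$ for large families of generalized Montesinos knots. To our knowledge, no knot in $S^3$ with $r<g$, prime or composite, was previously known.

Our estimates also hold for suitable Dehn fillings of the knots. This gives closed hyperbolic examples with no homology.

\begin{theorem}\label{thm:closed}
For every sufficiently large $m$ there is a hyperbolic integral homology sphere $Z$, obtained by Dehn surgery on a knot in $S^3$, with
$$r(Z)\leqslant \rho m+1 \quad \text{and} \quad g(Z)\geqslant (\rho+1)m+1.$$
\end{theorem}

\subsection{Organization}
Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:drilling} we explain how to drill a manifold without losing the difference between genus and rank, and we define $\rho$. In Section \ref{sec:cosets} we prove Theorem \ref{thm:coset}, which gives a free coset of knots satisfying Theorem \ref{thm:main}. In Section \ref{sec:fillings} we prove Theorem \ref{thm:closed} and list some questions that our method leaves open.

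\section{Preliminaries}
\label{sec:prelim}

All $3$-manifolds are compact, connected and orientable. We write $\nu(\cdot)$ for a regular neighborhood, and we take closures of complements without mention. A $3$-manifold is \textit{simple} if it is irreducible and boundary irreducible, and all its incompressible tori and properly embedded incompressible annuli are boundary parallel. A \textit{meridian} of a handlebody is an essential curve on its boundary that bounds a disk in it. A \textit{complete system} of meridians bounds disjoint disks that cut the handlebody into one ball.

\subsection{Heegaard genus, filling and drilling}
A compression body is obtained from $\Sigma\times[0,1]$, where $\Sigma$ is a closed connected surface, by attaching $2$-handles along $\Sigma\times\{1\}$ and capping the resulting spheres with balls. A Heegaard splitting is a decomposition into two compression bodies that meet along $\Sigma\times\{0\}$. For a non-separating curve $\gamma\subset\partial M$, we write $M[\gamma]$ for the result of attaching a $2$-handle to $M$ along $\gamma$.

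\begin{theorem}\label{thm:genus}
Heegaard genus has the following properties, for manifolds with no spheres in their boundary.
\begin{enumerate}
\item If $M'$ is obtained from $M$ by attaching $2$-handles and capping the resulting spheres, then $g(M')\leqslant g(M)$. This applies in particular to Dehn filling.
\item We have $g(M_1\# M_2)=g(M_1)+g(M_2)$.
\item If $\partial M$ is connected of genus $h$ and $M$ is not a handlebody, then $g(M)\geqslant h+1$.
\item There is a closed $3$-manifold $N_0$ with $r(N_0)=2$ and $g(N_0)=3$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1), the handles and balls enlarge the compression bodies of a splitting of $M$ to compression bodies in $M'$. Part (2) follows from Haken's lemma \cite{Haken}; see \cite{CG} for manifolds with boundary. In (3), every splitting has genus at least $h$. If the genus is $h$, the compression body containing $\partial M$ is a product, and $M$ is a handlebody. Part (4) is proved in \cite{BZ}, with $N_0$ Seifert fibered.
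\end{proof}

\begin{definition}
Let $\Gamma$ be a finite graph in a $3$-manifold $X$. Suppose that $\Gamma$ meets $\partial X$ only in vertices of valence one, and that every component of $\Gamma$ meets $\partial X$. We call $X\setminus\nu(\Gamma)$ an \textit{excavation} of $X$.
\end{definition}

An excavation of an excavation of $X$ is an excavation of $X$. If $X$ lies in a closed manifold and its complement is a handlebody, then the complement of any excavation of $X$ is again a handlebody.

\begin{theorem}[Myers \cite{Myers}]\label{thm:myers}
Let $X$ be a $3$-manifold whose boundary is non-empty and contains no spheres. Every properly embedded arc in $X$ is homotopic, relative to its endpoints, to an arc whose exterior is simple.
\end{theorem}

\subsection{The curve graph and amalgamations}
Let $F$ be a closed surface of genus at least two. The vertices of its curve graph are the isotopy classes of essential simple closed curves, and edges join classes with disjoint representatives. We write $d$ for the distance in this graph. The \textit{distance} of a Heegaard splitting is the least value of $d(x,y)$, where $x$ bounds a disk on one side and $y$ bounds a disk on the other.

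\begin{theorem}\label{thm:distance}
\begin{enumerate}
\item For all $g\geqslant 2$ and $n\geqslant 1$, there is a knot in $S^3$ whose exterior has a Heegaard splitting of genus $g$ and distance at least $n$.
\item If a $3$-manifold has a Heegaard surface of genus at least two that compresses on both sides and has distance at least $3$, then it is simple.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is the main theorem of \cite{MMS}. For (2), an essential sphere or disk forces the distance to be at most $1$ \cite{Haken, CG}. An essential torus or annulus forces it to be at most $2$ \cite{Hempel, Scharlemann}.
\end{proof}

The next theorem extends a result of Lackenby \cite{Lackenby}. It allows the two pieces to contain essential annuli, which we will need.

\begin{theorem}[Li \cite{Li10}]\label{thm:li}
Let $M_1$ and $M_2$ be irreducible $3$-manifolds whose boundaries are connected, incompressible and of the same genus $h\geqslant 2$. Suppose that neither is an $I$-bundle. There are essential curves $u_i\subset\partial M_i$ and a number $R$ such that every gluing map $\varphi\colon\partial M_2\to\partial M_1$ with $d(u_1,\varphi(u_2))\geqslant R$ satisfies
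$$g(M_1\cup_\varphi M_2)=g(M_1)+g(M_2)-h.$$
\end{theorem}

In \cite{Li10} the complexity of such a gluing is the distance between the boundaries of two fixed essential surfaces, one in each $M_i$. The curve $u_i$ may be taken to be any boundary component of the surface in $M_i$.

\subsection{Stallings twists and free subgroups}
Let $V$ be a handlebody in a closed manifold $Y$, and let $K$ be a knot in $V$. A meridian $a$ of $V$ bounds a disk in $Y$, and this disk induces the same framing on $a$ as $\partial V$ does. As for a Stallings twist on a fiber surface, cutting $Y$ along $\partial V$ and regluing by the Dehn twist $\tau_a$ does not change $Y$. Indeed, $\tau_a$ extends over $V$ as a twist along the disk. The only effect is to replace $K$ by its image under this extension.

\begin{lemma}\label{lem:free}
Let $V$ be a handlebody of genus at least two. There is a free subgroup $H<\Mod(\partial V)$ of rank two such that:
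\begin{enumerate}
\item every element of $H$ extends over $V$ and acts trivially on $H_1(\partial V;\Z)$;
\item for any essential curves $x,y\subset \partial V$ and any $R$, only finitely many $\varphi\in H$ satisfy $d(x,\varphi(y))<R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be a separating meridian, and let $\psi$ be a pseudo-Anosov class that extends over $V$ \cite{FL}. By \cite[Proposition 4.6]{MM}, the separating meridian $b=\psi^j(a)$ satisfies $d(a,b)\geqslant 3$ for large $j$. Then $a$ and $b$ fill $\partial V$, so $f_1=\tau_a\tau_b^{-1}$ is pseudo-Anosov \cite{Th88}. Every element of $\langle\tau_a,\tau_b\rangle$ satisfies (1).

The stabilizer of the pair of invariant laminations of $f_1$ contains $\langle f_1\rangle$ with finite index, so it does not contain $\tau_a$. Hence $f_1$ and $f_2=\tau_af_1\tau_a^{-1}$ have no invariant lamination in common. For large $p$, the group $H=\langle f_1^p,f_2^p\rangle$ is therefore free of rank two and convex cocompact \cite{FM}. Its orbit maps to the curve graph are quasi-isometric embeddings \cite{KL}, which gives (2).
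\end{proof}

\section{Drilling with control on rank and genus}
\label{sec:drilling}

\subsection{Blocks}
We first describe the pieces that will be attached along annuli.

\begin{definition}\label{def:block}
Let $U$ be a solid torus and let $A\subset\partial U$ be an annulus whose core $\gamma$ generates $\pi_1(U)$. A pair $(P,A)$ is a \textit{block} if:
\begin{enumerate}
\item[(B1)] $P$ is an excavation of $U$, made away from $A$;
\item[(B2)] $P$ is irreducible and contains no incompressible torus;
\item[(B3)] the boundary of every compressing disk for $\partial P$ meets $\gamma$ at least twice.
\end{enumerate}
\end{definition}

By (B1), the class of $\gamma$ in $\pi_1(P)$ maps to a generator of $\pi_1(U)\cong\Z$. So it is non-trivial and is not a proper power, and $\gamma$ does not separate the connected surface $\partial P$. An excavation of $U$ with torus boundary is isotopic to $U$, so (B3) implies that $\partial P$ has genus at least two.

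\begin{lemma}\label{lem:trefoil}
There is a block $(P,A)$ with $r(P)=2$ and $g(P[\gamma])\geqslant 2$.
\end{lemma}

\begin{proof}
Write $S^3=U\cup U'$ as a union of two solid tori, and draw a trefoil $J$ on their common boundary. Divide $J$ into two arcs and push their interiors into $U$ and $U'$. We obtain boundary parallel arcs $t\subset U$ and $t'\subset U'$. Choose a meridian disk $D$ of $U'$ that misses a disk of parallelism for $t'$. Put $\gamma=\partial D$ and $A=\nu(D)\cap\partial U$. Then $\gamma$ generates $\pi_1(U)$.

The manifold $P=U\setminus\nu(t)$ is a handlebody of genus two. So it has rank two and satisfies (B1) and (B2). The ball $B=U'\setminus\nu(D)$ meets $J$ in the trivial arc $t'$, so $B\cup\nu(t)$ is a regular neighborhood of $J$. Its complement is $P\cup\nu(D)$. Thus $P[\gamma]=E(J)$, which has genus at least two by Theorem \ref{thm:genus}(3).

It remains to check (B3). If a compressing disk meets $\gamma$ once, then $\gamma$ belongs to a basis of the free group $\pi_1(P)$. If a compressing disk misses $\gamma$, then $\gamma$ is conjugate into a free factor of rank one. As $\gamma$ is not a proper power, it again belongs to a basis. In both cases $\pi_1(P[\gamma])\cong\Z$, which is false for the trefoil.
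\end{proof}

\subsection{Attaching blocks along meridians}
The following proposition is the main step of the paper.

\begin{proposition}\label{prop:attach}
Let $N$ be a closed $3$-manifold, and let $X\subset N$ be a simple submanifold whose complement is a handlebody of genus $k\geqslant 2$. Let $\gamma_1,\ldots,\gamma_k\subset\partial X$ be a complete system of meridians of this handlebody. Let $(P,A)$ be a block, and let $\gamma$ be the core of $A$. For every sufficiently large $m$ there is an excavation $M$ of $X$, made away from the curves $\gamma_j$, such that:
\begin{enumerate}
\item $r(M)\leqslant r(N)+m\, r(P)$;
\item $g(M)\geqslant g(M[\gamma_1])\geqslant g(N)+m\, g(P[\gamma])$;
\item $M$ is irreducible and boundary irreducible, contains no incompressible torus, and is not an $I$-bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a base point $*\in X$. The map $\pi_1(X)\to\pi_1(N)$ is onto, and its kernel is the normal closure of the curves $\gamma_j$. Choose $a_1,\ldots,a_{r(N)}\in\pi_1(X)$ whose images generate $\pi_1(N)$. Every element of $\pi_1(X)$ is a word in the $a_l$ multiplied by finitely many conjugates of the $\gamma_j^{\pm1}$. Applying this to a finite generating set, we get
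\begin{equation}\label{eq:generators}
\pi_1(X)=\langle a_1,\ldots,a_{r(N)},\, c_1,\ldots,c_m\rangle,
\end{equation}
where each $c_i$ is freely homotopic to some $\gamma_{j(i)}$. We may add redundant elements $c_i$. So $m$ can be any sufficiently large integer, and we may assume that every $j\in\{1,\ldots,k\}$ occurs as some $j(i)$.

Choose disjoint annuli $A_1,\ldots,A_m\subset\partial X$ that miss all the $\gamma_j$, with the core of $A_i$ parallel to $\gamma_{j(i)}$. Take copies $P_1,\ldots,P_m$ of $P$, and identify the copy of $A$ in $P_i$ with $A_i$. Set
$$M=X\cup_{A_1}P_1\cup_{A_2}\cdots\cup_{A_m}P_m.$$
If we attached copies of the solid torus $U$ instead, the result would be homeomorphic to $X$, because $A$ is longitudinal in $U$. The homeomorphism can be taken to be the identity on $X$ outside small neighborhoods of the $A_i$. By (B1), it identifies $M$ with an excavation of $X$ made away from the $\gamma_j$. In the rest of the proof we use the description of $M$ as a union.

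\vskip 0.06in
\noindent{\it Proof of (1).}
Since $c_i$ is freely homotopic to the core of $A_i$, there is a path $p_i$ in $X$ from $*$ to this core such that $c_i$ is represented by following $p_i$, then the core, then $p_i$ backwards. Let $G_i<\pi_1(M,*)$ be the image of $\pi_1(P_i)$, based by means of $p_i$. It is generated by $r(P)$ elements, and it contains $c_i$.

Let $G$ be the subgroup generated by the $a_l$ and the $G_i$. By \eqref{eq:generators}, $G$ contains the image of $\pi_1(X)$. By van Kampen's theorem, $\pi_1(X)$ and the $G_i$ generate $\pi_1(M)$, whichever paths $p_i\subset X$ are used. So $G=\pi_1(M)$, and (1) follows.

\vskip 0.06in
\noindent{\it Proof of (2).}
For each $i$, take two curves on $\partial X$ that are parallel to the core of $A_i$ and lie just outside $A_i$, one on each side. These $2m$ curves and $\gamma_1$ lie in $\partial M$. Let $\widehat M$ be obtained from $M$ by attaching $2$-handles along all of them and capping the resulting spheres. By Theorem \ref{thm:genus}(1),
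$$g(M)\geqslant g(M[\gamma_1])\geqslant g(\widehat M).$$

The same curves bound disjoint disks in the handlebody $N\setminus X$. They include a parallel copy of every $\gamma_j$, so the disks cut this handlebody into balls. Hence the union of $X$ and the $2$-handles is $N$ with a number of balls removed. For each $i$ one of these balls, say $B_i$, lies between the two disks next to $A_i$. The sphere $\partial B_i$ contains $A_i$ and no other annulus $A_{i'}$. The boundaries of the other balls are capped in $\widehat M$. Therefore
$$\widehat M=\big(N\setminus(B_1\cup\cdots\cup B_m)\big)\cup_{A_1}P_1\cup_{A_2}\cdots\cup_{A_m}P_m.$$

Push $\partial B_i$ slightly into $N\setminus(B_1\cup\cdots\cup B_m)$. The resulting sphere cuts off from $\widehat M$ the union of $P_i$ and a shell $S^2\times[0,1]$, glued along $A_i$. Capping the sphere turns the shell into a ball that meets $P_i$ in $A_i$, that is, into a $2$-handle attached along $\gamma$. It follows that
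$$\widehat M\cong N\,\#\,P[\gamma]\,\#\cdots\#\,P[\gamma],$$
with $m$ copies of $P[\gamma]$. Theorem \ref{thm:genus}(2) now gives (2).

\vskip 0.06in
\noindent{\it Proof of (3).}
Put $\mathcal A=A_1\cup\cdots\cup A_m$. These annuli are incompressible in $X$, because $X$ is boundary irreducible, and in the $P_i$, because $\gamma$ is non-trivial in $\pi_1(P)$. Since $X$ and $P$ are irreducible, so is $M$. Moreover, $\pi_1(X)$ injects in $\pi_1(M)$.

Suppose that $D$ is a compressing disk for $\partial M$, chosen to meet $\mathcal A$ in as few components as possible. Since $\mathcal A$ is incompressible, there are no circles of intersection. No arc of intersection is inessential in $\mathcal A$: surgery along an outermost such arc would give two disks with fewer intersections, and one of them would be a compressing disk. So if $D$ meets $\mathcal A$, an arc that is outermost in $D$ cuts off a disk in $X$ or in some $P_i$ whose boundary crosses the core of an annulus $A_i$ exactly once. This contradicts the boundary irreducibility of $X$, or (B3). Thus $D$ misses $\mathcal A$, and lies in $X$ or in some $P_i$. For the same two reasons, $\partial D$ bounds a disk in $\partial X$ or in $\partial P_i$. This disk cannot contain any of the essential annuli $A_i$, so it lies in $\partial M$. This is a contradiction, and $M$ is boundary irreducible.

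Next suppose that $T$ is an incompressible torus in $M$, isotoped to meet $\mathcal A$ minimally. Neither $X$ nor $P$ contains an incompressible torus, so $T$ meets $\mathcal A$. The curves of intersection are essential in both $T$ and $\mathcal A$. Hence some component of $T\cap P_i$ is an annulus $C$ whose boundary bounds a subannulus $A'\subset A_i$. By (B2), the torus $C\cup A'$, pushed into the interior of $P_i$, is compressible. It does not lie in a ball, since it contains a curve homotopic to $\gamma$. As $P_i$ is irreducible, $C\cup A'$ bounds a solid torus in $P_i$. The core of $A'$ is a longitude of this solid torus, because $\gamma$ is non-trivial and is not a proper power. So $C$ is parallel to $A'$, and an isotopy across the solid torus reduces $T\cap\mathcal A$. This is a contradiction.

Finally, $\partial M$ is connected and incompressible. If $M$ were an $I$-bundle, it would be a twisted $I$-bundle over a closed surface, and every closed orientable incompressible surface in it would be parallel to $\partial M$. But a copy of $\partial X$ pushed into $X$ is incompressible in $M$, and it has genus $k$, while $\partial M$ has genus at least $k+m$.
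\end{proof}

\subsection{A block with more genus than rank}
We will apply Proposition \ref{prop:attach} twice. The first application carries the example of Boileau and Zieschang into a solid torus.

\begin{theorem}\label{thm:surplus}
There are an integer $\rho>0$ and a block $(P,A)$ such that $r(P)\leqslant\rho$ and $g(P[\gamma])\geqslant\rho+1$.
\end{theorem}

\begin{proof}
The manifold $N_0$ of Theorem \ref{thm:genus}(4) is obtained by surgery on a link $L\subset S^3$ \cite{Lickorish}. Let $O$ be an unknot disjoint from $L$, and let $U=S^3\setminus\nu(O)$. Let $A\subset\partial U$ be an annulus whose core $\gamma$ is a meridian of $O$. Then $\gamma$ generates $\pi_1(U)$.

Join each component of $L$ to $\partial U\setminus A$ by an arc, and remove from $U$ a regular neighborhood of $L$ and these disjoint arcs. By Theorem \ref{thm:myers} we can remove one further arc, with endpoints in $\partial U\setminus A$, so that the remaining manifold $X$ is simple. Thus $X$ is an excavation of $U$ made away from $A$.

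Since $X$ is disjoint from $\nu(L)$, it is also a submanifold of $N_0$. Its complement in $N_0$ consists of $\nu(O)$ and the surgery solid tori, joined by $1$-handles. This is a handlebody of genus at least two, and $\gamma$ is a non-separating meridian of it. Extend $\gamma$ to a complete system $\gamma_1=\gamma,\gamma_2,\ldots,\gamma_k$.

Apply Proposition \ref{prop:attach} to $X\subset N_0$ and to the block of Lemma \ref{lem:trefoil}, with some admissible value $m_1$ of $m$. Call the result $P$. After shrinking $A$, it is an excavation of $U$ made away from $A$. It satisfies (B2) and (B3) by part (3) of the proposition. Parts (1) and (2) give
$$r(P)\leqslant 2+2m_1 \quad\text{and}\quad g(P[\gamma])\geqslant 3+2m_1.$$
So we may take $\rho=2+2m_1$.
\end{proof}

From now on $\rho$ is this integer. The second application places many copies of the new block in a given manifold.

\begin{corollary}\label{cor:handlebody}
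Let $Y$ be a closed $3$-manifold. For every sufficiently large $m$ there is a handlebody $V\subset Y$, of genus at least two, whose exterior $M$ satisfies
$$r(M)\leqslant r(Y)+\rho m \quad\text{and}\quad g(M)\geqslant g(Y)+(\rho+1)m.$$
Moreover, $M$ is irreducible and boundary irreducible, contains no incompressible torus, and is not an $I$-bundle.
\end{corollary}

\begin{proof}
Remove a solid torus from $Y$, and then an arc given by Theorem \ref{thm:myers}. We obtain a simple submanifold $X\subset Y$ whose complement is a handlebody of genus two. Apply Proposition \ref{prop:attach} with $N=Y$ and the block of Theorem \ref{thm:surplus}. The resulting manifold $M$ is an excavation of $X$, so its complement in $Y$ is a handlebody.
\end{proof}

\section{Free cosets of knots in 3-manifolds}
\label{sec:cosets}

We now replace the handlebody of Corollary \ref{cor:handlebody} by a knot inside it. This costs at most one generator. After suitable Stallings twists, it also raises the genus by at least one.

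\subsection{A knot in a handlebody}

\begin{lemma}\label{lem:knot}
Every handlebody $V$ of genus $h\geqslant 2$ contains a knot $K$ whose exterior $Q=V\setminus\nu(K)$ has the following properties.
\begin{enumerate}
\item $Q$ is simple.
\item $\pi_1(Q)$ is generated by the image of $\pi_1(\partial V)$ and one more element.
\item For all but finitely many slopes $s$ on $\partial\nu(K)$, the Dehn filling $Q(s)$ is simple, is not an $I$-bundle, and has $g(Q(s))\geqslant h+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:distance}(1), there is a knot $K\subset S^3$ with a Heegaard splitting $E(K)=W\cup_\Sigma W'$ of genus $h+1$ and distance at least $3$. Let $W$ be the side containing $\partial E(K)$, so that $W'$ and $W\cup\nu(K)$ are handlebodies. They form a Heegaard splitting of $S^3$, which is standard by Waldhausen's theorem \cite{Wal68}. In particular, there is a disk $D\subset W'$ whose boundary meets the boundary of a disk of $W\cup\nu(K)$ exactly once.

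Let $C$ be a regular neighborhood of $\Sigma\cup D$ in $W'$. Then $W\cup\nu(K)\cup C$ is a handlebody of genus $h$, and we identify it with $V$. We have a Heegaard splitting $Q=W\cup_\Sigma C$. Every compressing disk for $\Sigma$ in $C$ lies in $W'$, so this splitting has distance at least $3$. Theorem \ref{thm:distance}(2) gives (1).

The compression body $C$ is a collar of $\partial V$ with one $1$-handle attached, and $Q$ is obtained from $C$ by attaching handles of index at least two. This gives (2).

By (1) and Thurston's hyperbolization theorem, $Q$ has a hyperbolic structure with one cusp and with $\partial V$ totally geodesic. By the hyperbolic Dehn filling theorem, applied to the double of $Q$ along $\partial V$, all but finitely many $Q(s)$ are hyperbolic with totally geodesic boundary \cite{Th82}. Such a manifold is simple, and is neither an $I$-bundle nor a handlebody. Now (3) follows from Theorem \ref{thm:genus}(3).
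\end{proof}

\begin{lemma}\label{lem:hyperbolic}
Let $M$ be an irreducible, boundary irreducible $3$-manifold that contains no incompressible torus and has connected boundary of genus at least two. Let $Q'$ be a simple $3$-manifold with one boundary component $F\cong\partial M$, and whose other boundary components, if any, are tori. For every gluing map $\varphi\colon F\to\partial M$, the interior of $M\cup_\varphi Q'$ is hyperbolic of finite volume.
\end{lemma}

\begin{proof}
Both pieces are irreducible and $F$ is incompressible in both. So the union is irreducible and Haken. Isotope an incompressible torus to meet $F$ minimally. If it still meets $F$, then it meets $Q'$ in incompressible annuli. These are parallel into $F$, contradicting minimality. So the torus lies in $Q'$, where it is parallel to a boundary torus.

A closed, separating, incompressible surface of genus at least two in a Seifert fibered space cuts it into $I$-bundles. Since $Q'$ is not an $I$-bundle, the union is not Seifert fibered. The lemma follows from Thurston's hyperbolization theorem \cite{Th82}.
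\end{proof}

\subsection{Stallings twists and cosets of gluing maps}
Let $K$ be a knot in a handlebody $V\subset Y$. If $\varphi\in\Mod(\partial V)$ extends over $V$, we write $K_\varphi\subset Y$ for the image of $K$ under an extension. If $M=Y\setminus V$ and $Q=V\setminus\nu(K)$, then
$$E(K_\varphi)=M\cup_\varphi Q.$$
The next theorem implies Theorem \ref{thm:main}.

\begin{theorem}\label{thm:coset}
Let $Y$ be a closed $3$-manifold. For every sufficiently large $m$ there are a handlebody $V\subset Y$, a knot $K\subset V$, and a coset $\varphi_0H_0$ of a rank two free subgroup of $\Mod(\partial V)$, such that every $\varphi\in\varphi_0H_0$ extends over $V$ and:
\begin{enumerate}
\item the knot $K_\varphi\subset Y$ is hyperbolic;
\item $r(E(K_\varphi))\leqslant r(Y)+\rho m+1$;
\item $g(E(K_\varphi))\geqslant g(Y)+(\rho+1)m+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $V$ and $M$ from Corollary \ref{cor:handlebody}, and let $h$ be the genus of $V$. Take $K$ and $Q$ from Lemma \ref{lem:knot}, and $H$ from Lemma \ref{lem:free}.

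For every $\varphi\in H$, the knot $K_\varphi$ is hyperbolic by Lemma \ref{lem:hyperbolic}. By Lemma \ref{lem:knot}(2), its group is generated by $\pi_1(M)$ and one more element. Hence
$$r(E(K_\varphi))\leqslant r(M)+1\leqslant r(Y)+\rho m+1.$$

Fix a slope $s$ as in Lemma \ref{lem:knot}(3). The manifolds $M$ and $Q(s)$ satisfy the hypotheses of Theorem \ref{thm:li}, which provides curves $u_1,u_2$ and a number $R$. By Lemma \ref{lem:free}(2), the set
$$S=\{\varphi\in H \ : \ d(u_1,\varphi(u_2))<R\}$$
is finite. The closed manifold $Z_\varphi=M\cup_\varphi Q(s)$ is a Dehn filling of $E(K_\varphi)$. So for $\varphi\in H\setminus S$, Theorems \ref{thm:genus}(1) and \ref{thm:li} give
\begin{equation}\label{eq:genus}
\begin{aligned}
g(E(K_\varphi))\geqslant g(Z_\varphi)&=g(M)+g(Q(s))-h\\
&\geqslant g(M)+1\geqslant g(Y)+(\rho+1)m+1.
\end{aligned}
\end{equation}

It remains to find a coset that avoids $S$. Choose $\varphi_0\in H\setminus S$ and a free basis $x,y$ of $H$. Let $q$ be larger than the word length of every element of the finite set $\varphi_0^{-1}S$, and put $H_0=\langle x^q,y^q\rangle$. The non-trivial elements of $H_0$ have length at least $q$, and $\varphi_0^{-1}S$ does not contain the identity. Hence $\varphi_0H_0$ is disjoint from $S$.
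\end{proof}

For $Y=S^3$ these knots satisfy $t(K_\varphi)-r(E(K_\varphi))\geqslant m-1$. The difference is thus unbounded over hyperbolic knots, so it exceeds any given $n$ for infinitely many of them. This proves Corollary \ref{cor:tunnel}.

\section{Dehn fillings of knots in the 3-sphere}
\label{sec:fillings}

The lower bound \eqref{eq:genus} was obtained on a Dehn filling. To get homology spheres we only have to choose the slope.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Follow the proof of Theorem \ref{thm:coset} with $Y=S^3$. Lemma \ref{lem:knot}(3) excludes only finitely many slopes, so we may take $s$ to be the slope $1/j$ of the knot $K\subset S^3$, for some large $j$. Then $M\cup_{\mathrm{id}}Q(s)$ is an integral homology sphere.

By the Mayer--Vietoris sequence, $H_1(Z_\varphi)$ is the cokernel of the map
$$H_1(\partial V)\longrightarrow H_1(M)\oplus H_1(Q(s))$$
determined by $\varphi$ and the two inclusions. Elements of $H$ act trivially on $H_1(\partial V)$, so this map does not depend on $\varphi\in H$. Thus every $Z_\varphi$ is an integral homology sphere.

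Take $Z=Z_\varphi$ with $\varphi\in H\setminus S$. It is obtained by Dehn surgery on $K_\varphi$, and it is hyperbolic by Lemma \ref{lem:hyperbolic}. Its group is a quotient of the group of $K_\varphi$, so $r(Z)\leqslant\rho m+1$. Finally, $g(Z)\geqslant(\rho+1)m+1$ by \eqref{eq:genus}.
\end{proof}

\begin{remark}
We have not estimated $\rho$, and the ranks of our knots are large. In particular we do not decide whether every two-generator knot in $S^3$ has tunnel number one. All our examples contain closed essential surfaces, so they say nothing about small knots or non-Haken manifolds. We also do not know whether the ratio of rank to genus can be arbitrarily small. Lastly, our generators need not be meridians of the knot, so Theorem \ref{thm:main} does not settle the question of Cappell and Shaneson on meridional rank and bridge number.
\end{remark}

\end{document}
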